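\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\L{\mathcal{L}}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\begin{document}

\title{Uniform Boundary Controllability\\ and Rigidity of Periodic Media in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the planar periodic media with Lipschitz coefficients in which the wave equation is exactly controllable from the boundary, uniformly in the period $\e$. They are the media obtained from a homogeneous one by an area-preserving change of variables. In every other medium the cost of control is at least $e^{c/\e}$, already for modes with eigenvalues of order $\e^{-2}$. The main step is a two-dimensional Borg theorem: every such medium carries Bloch waves of arbitrarily small group velocity near some positive frequency.
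\end{abstract}

\section{\bf Introduction}

Can waves in a finely structured medium be brought to rest from the boundary, at a cost that stays bounded as the structure becomes finer? J.-L. Lions raised this question in \cite{Lions} for the operator $\partial_t^2+\L_\e$, where
\begin{equation}
\L_\e=-\dv\big(A(x/\e)\nabla\big),\qquad 0<\e\le 1 .
\end{equation}
We answer it here in two dimensions. Our standing assumption on the $d\times d$ matrix $A$ is that
\begin{equation}\label{A}
A \text{ is real, symmetric, uniformly elliptic, $\mathbb Z^d$-periodic and Lipschitz.}
\end{equation}

Let $\Omega\subset\R^d$ be a bounded $C^2$ domain and $S_T=\partial\Omega\times(0,T)$. For initial data in $L^2(\Omega)\times H^{-1}(\Omega)$ one looks for Dirichlet data $g_\e\in L^2(S_T)$ that bring the solution of $(\partial_t^2+\L_\e)v_\e=0$ to rest at time $T$. The dual problem concerns the solutions of
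\begin{equation}\label{wave}
(\partial_t^2+\L_\e)u_\e=0 \ \text{ in }\Omega\times(0,T),\qquad u_\e=0\ \text{ on }S_T,\qquad (u_\e,\partial_tu_\e)|_{t=0}=(\varphi_0,\varphi_1),
\end{equation}
and the observability inequality
\begin{equation}\label{obs}
\|\nabla\varphi_0\|_{L^2(\Omega)}^2+\|\varphi_1\|_{L^2(\Omega)}^2\le K\int_0^T\!\!\!\int_{\partial\Omega}|\nabla u_\e|^2\,dS\,dt .
\end{equation}
Let $\mathcal A_N$ be the span of the Dirichlet eigenfunctions of $\L_\e$ with eigenvalues at most $N$. We write $K_\e(T,N)$ for the best constant in \eqref{obs} when $\varphi_0,\varphi_1\in\mathcal A_N$, and $K_\e(T)=\sup_NK_\e(T,N)$. By the Hilbert Uniqueness Method \cite{Lions}, $K_\e(T)$ is comparable to the square of the cost of exact control, and $K_\e(T,N)$ plays the same role when only the projection of the final state onto $\mathcal A_N$ has to vanish. Lions' question is thus whether $K_\e(T)$ is bounded in $\e$ for some $T$.

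We call $A$ \emph{trivial} if there are a constant matrix $A_0$ and a $C^1$ diffeomorphism $\Phi$ of $\R^d$, with $\Phi(y)-y$ periodic, such that
\begin{equation}\label{trivial}
\det\nabla\Phi=1\qquad\text{and}\qquad(\nabla\Phi)A(\nabla\Phi)^T=A_0 .
\end{equation}
In that case $\Phi(y)-y$ is, up to a constant, the usual corrector, and $A_0$ is the homogenized matrix. So the condition can be checked from the cell problem. A scalar matrix $a(y)I$ is trivial only if $a$ is constant.

\begin{thm}\label{main1}
Let $d=2$, let $A$ satisfy \eqref{A}, and let $\Omega$ be a bounded $C^2$ domain.
\begin{enumerate}
\item[\rm(i)] If $A$ is trivial, there are $T_0$ and $C$ such that $K_\e(T)\le C/T$ for all $T\ge T_0$ and $0<\e\le1$.
\item[\rm(ii)] If $A$ is not trivial, there is a finite number $\Lambda_*$, depending only on $A$, with the following property. For every $\Lambda>\Lambda_*$ and every $T>0$ there are $c,\e_0>0$ such that
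\begin{equation}\label{expcost}
K_\e(T,\Lambda\e^{-2})\ge e^{c/\e}\qquad\text{for }0<\e<\e_0 .
\end{equation}
\end{enumerate}
In particular, uniform exact controllability holds if and only if $A$ is trivial.
\end{thm}

Isotropic media made of parallel fibres are covered in every dimension.

\begin{cor}\label{fibre}
Let $d\ge2$ and let $A=a(y_1,y_2)I$ satisfy \eqref{A}. If $a$ is not constant, the conclusion of Theorem \ref{main1}\,{\rm(ii)} holds.
\end{cor}

That uniform controllability can fail was discovered by M.~Avellaneda, C.~Bardos and J.~Rauch \cite{ABR}. Later work has concentrated on the modes that remain controllable. C.~Castro and E.~Zuazua treated the case $d=1$ \cite{Castro,CZ}, and G.~Lebeau treated oscillating densities \cite{Lebeau}. For $\L_\e$ with $d\ge2$, F.~Lin and Z.~Shen \cite{LS} proved that $K_\e(T,N)$ is bounded when $T$ is large and $N\le cT^{-1}\e^{-1/2}$, and conjectured that $N\le\delta\e^{-2}$ is enough. The range has since been enlarged to $\delta\e^{-1}$ by J.~Geng, S.~Wang and W.~Wang \cite{GWW}, and to $\delta\e^{-4/3}$ by Z.~Huang and J.~Zhuge \cite{HZ}. These papers do not say in which media a frequency cutoff is needed at all. Theorem \ref{main1} shows that it is needed in every nontrivial planar medium, and that its order can never exceed $\e^{-2}$. We do not address the conjectured lower range here, and the classification of general media in dimension $d\ge3$ is left open.

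Theorem \ref{main1} comes from an inverse spectral theorem. For a periodic elliptic operator let $\lambda_1(\xi)\le\lambda_2(\xi)\le\cdots$ be the Bloch eigenvalues with quasimomentum $\xi\in\R^d$. We call $E$ a \emph{threshold} if there is a sequence of simple eigenvalues with
\begin{equation}\label{threshold}
\lambda_{n_j}(\xi_j)\to E\qquad\text{and}\qquad\nabla\lambda_{n_j}(\xi_j)\to0 .
\end{equation}
These are the energies at which group velocities become arbitrarily small. They include the critical values of simple bands, which produce the van Hove singularities \cite{vH}. The bottom of the spectrum is always a threshold. For Hill's operator the other thresholds are the ends of the open gaps, and G.~Borg \cite{Borg} proved that the potential is constant if there are none. In the plane the absence of gaps says very little about the coefficients \cite{Kuchment}. The absence of thresholds, on the other hand, turns out to be rigid.

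\begin{thm}\label{main2}
Let $d=2$.
\begin{enumerate}
\item[\rm(i)] If $A$ satisfies \eqref{A}, then $-\dv(A\nabla)$ has no positive threshold if and only if $A$ is trivial.
\item[\rm(ii)] If $V\in L^2_{\rm loc}(\R^2)$ is real and periodic with respect to a lattice, then $-\Delta+V$ has no threshold above the bottom of its spectrum if and only if $V$ is constant.
\end{enumerate}
\end{thm}

Since $\lambda_n(-\xi)=\lambda_n(\xi)$, every simple periodic or antiperiodic eigenvalue is a threshold. The whole difficulty therefore lies with media in which all these eigenvalues, except the lowest, are degenerate. Neither low nor high energies suffice to treat them. The coefficient $A(ny)$ has no positive threshold below $cn^2$, while a sum $V_1(x_1)+V_2(x_2)$ of finite-gap potentials has only finitely many thresholds. A different planar version of Borg's theorem is due to H.~Kn\"orrer and E.~Trubowitz \cite{KT}: the potential is constant if the complex Bloch variety contains the graph of an entire function. The hypothesis in Theorem \ref{main2} involves only real Bloch waves, and this is what control theory requires.

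We now outline the proof. At each energy we consider the complex Fermi curve. It has certain real ovals, which take the place of the open gaps of Hill's operator. Assuming that there is no positive threshold, we raise the energy and propagate two properties together. The first is that the real Fermi curve unfolds to a single convex curve. The second is that the complex curve is at most two-to-one over the imaginary part of the quasimomentum. The second property preserves the first. The first allows us to cross eigenvalues of any multiplicity, because a sum of lowest eigenvalues of a Hermitian pencil is concave, and so its convex summands must be linear. Each oval is attached to a fixed point outside the convex curve, and a topological obstruction prevents the oval from disappearing. As the convex curve eventually sweeps out the plane, there can be no ovals. The Fermi curve is then a conic, and the coefficients are constant.

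The description of Fermi curves near infinity goes back to I.~Krichever \cite{Krichever} and to \cite{KT,FKT}. Our proof for rough coefficients borrows weighted norms and an averaging argument from B.~Haberman and D.~Tataru \cite{HT}. The closest earlier work is that of A.~Ilina, I.~Krichever and N.~Nekrasov \cite{IKN}. They showed by a deformation argument that the Fermi curve of a positive analytic potential is an $M$-curve, and that its topological type persists until a periodic or antiperiodic eigenvalue is reached. We have to pass through all such eigenvalues. The two-to-one property is modelled on Harnack curves \cite{MR} and their appearance in the dimer model \cite{KO}. Sections \ref{s2} and \ref{s3} prove what we need of this picture, Sections \ref{s4} and \ref{s5} contain the main argument, and Section \ref{s6} returns to the wave equation.

\section{\bf Preliminaries}\label{s2}

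Until the end of Section \ref{s5} we take $d=2$. We begin by passing to isothermal coordinates.

\begin{lemma}\label{iso}
Let $A$ satisfy \eqref{A}. There are a lattice $\Gamma$ and positive $\Gamma$-periodic functions $\sigma$ (Lipschitz) and $\rho$ (continuous) such that $-\dv(A\nabla)$ and $-\rho^{-1}\dv(\sigma\nabla)$ have the same Bloch eigenvalues, after a linear change of $\xi$. If $\sigma$ and $\rho$ are constant, then $A$ is trivial.
\end{lemma}

\begin{proof}
The Beltrami equation of the metric $A^{-1}$ has a Lipschitz coefficient. It therefore has a solution $f$ which is a $C^1$ diffeomorphism of the plane \cite[Chapters 5 and 15]{AIM}, and
$$(\nabla f)A(\nabla f)^T=\sqrt{\det A}\,(\det\nabla f)\,I,\qquad \det\nabla f>0 .$$
For $k\in\mathbb Z^2\setminus\{0\}$ the map $f(\cdot+k)\circ f^{-1}$ is conformal and has no fixed point, so it is a translation. Thus $f(y)-Qy$ is periodic for some matrix $Q$, and $\det Q$ is the mean of $\det\nabla f$. The change of variables $x=f(y)$ gives the first assertion, with $\Gamma=Q\mathbb Z^2$, $\sigma\circ f=\sqrt{\det A}$ and $\rho\circ f=1/\det\nabla f$. If these are constant, $\Phi=Q^{-1}f$ satisfies \eqref{trivial}.
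\end{proof}

From now on $\Gamma$ is any lattice, $\mathbb T=\R^2/\Gamma$, and $\Gamma^*=\{k:k\cdot\Gamma\subset2\pi\mathbb Z\}$. The mean of $f$ over $\mathbb T$ is denoted by $[f]$. We study the operator $-\rho^{-1}\dv(\sigma\nabla)$, where
\begin{equation}\label{sr}
\sigma\in W^{1,4}(\mathbb T),\qquad\rho\in L^\infty(\mathbb T),\qquad\inf\sigma>0,\qquad\inf\rho>0 .
\end{equation}
Multiplication by $\sqrt\sigma$ transforms the form $\int\sigma|\nabla v|^2-E\rho|v|^2$ into $\int|\nabla u-bu|^2-Em|u|^2$. This is the form of $-\Delta+V_E$, where
\begin{equation}\label{VE}
V_E=\dv b+|b|^2-Em,\qquad b=\nabla\log\sqrt\sigma,\qquad m=\rho/\sigma .
\end{equation}
We use three standard facts, which follow from the min-max principle and analytic perturbation theory \cite{Kato}.
\begin{enumerate}
\item[(B1)] The functions $\sqrt{\lambda_n}$ are Lipschitz, with a constant independent of $n$.
\item[(B2)] One has $\inf\lambda_2>0$, $\lambda_1(0)=0$ and $\lambda_1(\xi)\ge c\dist(\xi,\Gamma^*)^2$. Near $0$ the function $\lambda_1$ is analytic and even, with positive definite Hessian.
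\item[(B3)] If $E_0$ is an eigenvalue of multiplicity $n$ at $\xi_0\in\R^2$, the eigenvalue problem near $(\xi_0,E_0)$ is holomorphically equivalent to that of an $n\times n$ matrix $E_0+G(\zeta)$, where $\zeta=\xi-\xi_0$. Here $G$ is holomorphic, Hermitian for real $\zeta$, and $G(0)=0$.
\end{enumerate}

Let $\mathcal V$ be the space of real distributions in $W^{-1,4}(\mathbb T)$. It contains $V_E$. For $V\in\mathcal V$ and $\xi\in\C^2$ the operator
$$H_V(\xi)=(-i\nabla+\xi)\cdot(-i\nabla+\xi)+V:\ H^1(\mathbb T)\to H^{-1}(\mathbb T)$$
is Fredholm of index zero. The \emph{Fermi curve} $F_V$ is the set of $\xi$ where it has a kernel, and the dimension of the kernel is the \emph{corank} of $\xi$. Locally the equation reduces, by a Schur complement, to a square matrix depending analytically on $(\xi,V)$. Its determinant $P$ is a \emph{local equation} of $F_V$, unique up to a nonvanishing factor. The curve is invariant under translation by $\Gamma^*$, and we count its points modulo $\Gamma^*$. It is also invariant under $\xi\mapsto\bar\xi$, under $\tau:\xi\mapsto-\bar\xi$, and hence under $\xi\mapsto-\xi$.

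We write $\xi=\alpha+i\eta$ with $\alpha,\eta\in\R^2$, and say that $\xi$ lies \emph{above} $\eta$. Put
$$w=\xi_1+i\xi_2,\qquad z=\xi_1-i\xi_2,\qquad\beta=(-\eta_2,\eta_1).$$
When vectors of $\R^2$ are read as complex numbers,
\begin{equation}\label{wz}
w=\alpha+\beta,\qquad\bar z=\alpha-\beta,\qquad(\xi+k)\cdot(\xi+k)=(w+k)(z+\bar k).
\end{equation}
A point of $F_V$ is \emph{positive} if $|P_z|>|P_w|$, \emph{negative} if $|P_z|<|P_w|$, and \emph{critical} otherwise. Thus a point is critical exactly when $\nu\cdot\nabla P=0$ for some real unit vector $\nu$, that is, when it is singular or has a real tangent. At a noncritical point the projection $F_V\ni\xi\mapsto\eta$ is a local diffeomorphism. Such points are \emph{stable}: they persist, with their sign, under small changes of $V$ and $\eta$. Along the positive part of the curve $|dz|<|dw|$, which by \eqref{wz} means that
\begin{equation}\label{mono}
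d\alpha\cdot d\beta>0 .
\end{equation}
The map $\tau$ preserves $\eta$ and exchanges positive and negative points. The map $\xi\mapsto-\xi$ preserves the sign.

A point with $\eta\ne0$ and $\alpha\in\frac12\Gamma^*$ will be called \emph{imaginary}. It is fixed by $\tau$, and therefore critical. For $\theta\in\frac12\Gamma^*/\Gamma^*$ set
$$Z_\theta=\{\eta\ne0:\ \theta+i\eta\in F_V\}.$$
The operator $H_V(\theta+i\eta)$ is conjugate to the real operator $-(\nabla-\eta)^2+V$ on periodic or antiperiodic functions. So its kernel has a real structure, and near imaginary points we take the local matrix to be real for real $\eta$.

A component of $Z_\theta$ is an \emph{oval} if it is a closed curve of nonzero curvature on which $\nabla P\neq0$. It is a \emph{node} if it is a point at which $\nabla P=0$ and the Hessian of $P$ in $\eta$ is definite. At a node, $F_V$ consists of two smooth branches with nonreal tangents, exchanged by $\tau$. A node is \emph{twisted} if its corank is two. An oval is \emph{twisted} if the real kernels along it form a M\"obius band. Finally, a critical point with $\eta\ne0$ is \emph{admissible} if it is imaginary and lies on a twisted node, on a twisted oval, or on an oval surrounding the origin.

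The next lemma shows that a twisted node cannot be removed by a perturbation.

\begin{lemma}\label{node}
Let $M_j(\zeta)$ be holomorphic $2\times2$ matrices near $0\in\C^2$, real for real $\zeta$, which converge uniformly to $M$. Suppose that $M(0)=0$ and that $\det M$ has positive definite Hessian at $0$. Then, in a fixed neighborhood of $0$ and for large $j$, the real zero set of $P_j=\det M_j$ is a twisted node or a twisted oval, which shrinks to $0$. Moreover, for each real unit vector $\nu$, all solutions of $P_j=\nu\cdot\nabla P_j=0$ in this neighborhood are real.
\end{lemma}

\begin{proof}
For real $\zeta$ write $M_j(\zeta)$ as the map $u\mapsto a_ju+c_j\bar u$ of $\C\cong\R^2$, so that $P_j=|a_j|^2-|c_j|^2$. In the limit $|da|>|dc|$ at $0$, so $da$ is invertible. Hence $a_j$ has exactly one zero $\zeta_j$ near $0$. This zero is nondegenerate, and $P_j(\zeta_j)\le0$. Since $P_j$ is uniformly convex, its real zero set is either the point $\zeta_j$, where then $M_j=0$, or an oval.

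Consider the second case. Inside the oval $|c_j|>|a_j|$. On the oval $|c_j|=|a_j|\ne0$, since $\nabla P_j\neq0$. So along the oval $c_j$ has winding number $0$ and $a_j$ has winding number $\pm1$. The kernel is given by $u/\bar u=-c_j/a_j$, and it turns through $\pm\pi$.

For the last assertion, note that the limiting system has a solution of multiplicity two at $0$, for every $\nu$. So the perturbed system has two solutions, counted with multiplicity. The node, or the two points where the oval is tangent to $\nu$, account for both.
\end{proof}

Let $c_0$ be one quarter of the length of a shortest nonzero vector in $\Gamma^*$.

\begin{lemma}\label{infty}
Let $\mathcal K\subset\mathcal V$ be compact and $0<\delta<c_0/10$. There is $R$ such that the following hold for $V\in\mathcal K$ and $|\eta|\ge R$.
\begin{enumerate}
\item[\rm(a)] At positive and critical points, $\dist(\bar z,\Gamma^*)<\delta$. Every critical point is admissible, satisfies $\dist(2\beta,\Gamma^*)<\delta$, and lies on a node or oval of diameter less than $\delta$.
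\item[\rm(b)] If $\dist(2\beta,\Gamma^*)\ge c_0$, there is exactly one positive point above $\eta$.
\end{enumerate}
In addition,
\begin{enumerate}
\item[\rm(c)] each $F_V$ contains a sequence of positive points with $|\eta|\to\infty$, $z\to0$ and $wz\to-[V]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|\eta|\ge1$ put $\omega_k=(1+|w+k|)(1+|\bar z+k|)$ and $\|u\|_\xi^2=\sum_k\omega_k|\hat u_k|^2$. Since $|w-\bar z|=2|\eta|$,
$$\omega_k\ge|\eta|\big(1+\min\{|w+k|,|\bar z+k|\}\big)\qquad\text{and}\qquad|w+k|^2\le C|\eta|\,\omega_k .$$
Split the frequencies of $u$ according to which term attains the minimum, and apply $H^{1/2}\subset L^4$ to each part after a shift of frequencies. With $w$ read as a real vector, we get
$$\|u\|_{L^4}\le C|\eta|^{-1/2}\|u\|_\xi,\qquad\|(\nabla+iw)u\|_{L^2}\le C|\eta|^{1/2}\|u\|_\xi .$$
As $\nabla(u\bar v)=\bar v(\nabla+iw)u+u\overline{(\nabla+iw)v}$, it follows that
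\begin{equation}\label{bil}
\big|[Vu\bar v]\big|\le C\|V\|_{W^{-1,4}}\|u\|_\xi\|v\|_\xi .
\end{equation}
For bounded $V$ the constant may be replaced by $\|V\|_\infty/|\eta|$. By density, the best constant in \eqref{bil} tends to $0$ as $|\eta|\to\infty$, uniformly on $\mathcal K$.

It suffices to prove (a) and (b) along subsequences. Let $V_j\in\mathcal K$ and $|\eta_j|\to\infty$, and suppose that $w_j$ and $\bar z_j$ converge modulo $\Gamma^*$. Call $k=k_j$ resonant if $w_j+k\to0$ or $\bar z_j+k\to0$. There are at most two resonant modes, and for them $\omega_k\sim|\eta_j|$. In a fixed small neighborhood of $\xi_j$ all other modes satisfy $|(w+k)(z+\bar k)|\ge c\,\omega_k$. By the preceding paragraph, the Schur complement on the resonant modes is
$$\operatorname{diag}\big((w+k)(z+\bar k)\big)+o(|\eta_j|),$$
uniformly in that neighborhood.

If there is no resonant mode, then $\xi_j\notin F_{V_j}$. If there is one, $P_j/|\eta_j|$ is asymptotic to a nonzero multiple of $z+\bar k$ or of $w+k$. The nearby points of the curve are positive in the first case and negative in the second, and exactly one of them lies above $\eta_j$.

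Suppose there are two, with $w_j+k\to0$ and $\bar z_j+k'\to0$. The point $\xi^0$ defined by $w=-k$, $\bar z=-k'$ is imaginary, with $\alpha=-(k+k')/2$. Complex conjugation exchanges the two modes, so in the basis of their real and imaginary parts the Schur complement at $\xi^0+i\zeta$ is real for real $\zeta$. Divide it by $|k-k'|$. Along a subsequence it converges to the real matrix of multiplication by $c(\zeta_1+i\zeta_2)$ on $\C$, with $|c|=1$. Lemma \ref{node} now applies. This proves (a). For (b), apply the case of one resonant mode at the point $z=0$, $w=2\beta$.

To prove (c), let $w$ be large with $\dist(w,\Gamma^*)\ge c_0$. For small $z$ only $k=0$ is resonant, and the local equation reads
$$wz+[V]+O\big(S(w)\big)=0,\qquad S(w)=\sum_{k\ne0}\frac{|\hat V_k|^2}{|k|\,(1+|w+k|)} .$$
By the above it has a solution $z=o(1)$, which is a positive point. The average of $S$ over $r<|w|<2r$ is at most $C\sum_{k\neq 0}|\hat V_k|^2|k|^{-2}\min\{|k|/r,1\}$. This tends to $0$ as $r\to\infty$, because $V\in H^{-1}$. Since the allowed $w$ fill a fixed proportion of the annulus, (c) follows.
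\end{proof}

\begin{lemma}\label{isolated}
For $V\in\mathcal V$ and a real unit vector $\nu$, the solutions of $P=\nu\cdot\nabla P=0$ are isolated. In particular, $F_V$ has no multiple component and contains no complex line with a real direction. Moreover, each $\lambda_n$ is simple on a dense open subset of $\R^2$.
\end{lemma}

\begin{proof}
Otherwise an irreducible component of $F_V$ consists of critical points. It is a closed analytic curve in $\C^2/\Gamma^*\cong(\C\setminus\{0\})^2$, so it is not compact and enters the region $|\eta|>R$. There the critical set has real dimension at most one, a contradiction. If $\lambda_n=\lambda_{n+1}$ on a closed disc, some level set $\{\lambda_n=E\}$ in the disc is infinite. It consists of singular points of $F_{V_E}$, which is impossible.
\end{proof}

\section{\bf Harnack potentials}\label{s3}

We call $V\in\mathcal V$ a \emph{Harnack potential} if every critical point of $F_V$ with $\eta\ne0$ is admissible. A \emph{hole} is a node, or the closed convex region bounded by an oval. The aim of this section is to show that the Harnack property can be lost only at $\eta=0$.

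\begin{lemma}\label{count}
Let $V$ be a Harnack potential. Let $p(\eta)$ be the number of positive points above $\eta$, and $h(\eta)$ the number of ovals surrounding $\eta$. Then $p+h=1$ outside $\{0\}\cup\bigcup_\theta Z_\theta$, and $p(\eta)\le1$ for every $\eta\ne0$.
\end{lemma}

\begin{proof}
The ovals and nodes are locally finite in $\R^2\setminus\{0\}$, and the distant ones are small. So $p$ and $h$ are finite and locally constant off the stated set. After a rotation, $F_V$ is given near a point $\eta_0$ of an oval by
$$\xi=\theta+i\eta_0+i\big(t,\ ct^2+\cdots\big),\qquad t\in\C,$$
with real coefficients and $c>0$. The map $t\mapsto\eta-\eta_0=(\Re t,\ c\Re t^2+\cdots)$ is a fold. Points just outside the oval have two preimages $t$ and $\bar t$, one of each sign, and points just inside have none. Hence $p+h$ does not change across an oval. The origin and the nodes do not disconnect the plane, so $p+h$ is constant. By Lemma \ref{infty} the constant is $1$. The last assertion follows by stability.
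\end{proof}

\begin{lemma}\label{limit}
Let $V$ be a Harnack potential, or a limit of Harnack potentials $V_j$.
\begin{enumerate}
\item[\rm(a)] Every critical point of $F_V$ with $\eta\ne0$ is imaginary.
\item[\rm(b)] An imaginary point $\theta+i\eta_0$ is the only point of $F_V$ above $\eta_0$. It is either a node, or a point where $\nabla P\ne0$ and $Z_\theta$ has nonzero curvature.
\item[\rm(c)] Every node is twisted, and so is every oval that does not surround the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{isolated}, a solution of $P=\nu\cdot\nabla P=0$ is isolated. It is therefore a limit of solutions of the same system for $V_j$, and this gives (a).

By stability and Lemma \ref{count}, $F_V$ has at most two noncritical points above any $\eta\ne0$. Fix $\eta_0\neq0$ and a real unit vector $\nu$. For a point $\xi^0\in F_V$ above $\eta_0$, let $I(\xi^0,\nu)$ be the intersection multiplicity of $F_V$ with the line $\nu\cdot(\xi-\xi^0)=0$. It is the sum of the orders of vanishing of $\nu\cdot(\xi-\xi^0)$ on the branches through $\xi^0$. On these branches the zero set of
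$$\Im\big(\nu\cdot(\xi-\xi^0)\big)=\nu\cdot(\eta-\eta_0)$$
thus consists of $2I(\xi^0,\nu)$ analytic half-arcs issuing from $\xi^0$.

No half-arc consists of critical points. Otherwise $\alpha$ would be constant on it by (a), so $\nu\cdot(\xi-\xi^0)$ would vanish on it, and the branch would be a line with a real direction. By analyticity, each half-arc is free of critical points near $\xi^0$, apart from $\xi^0$ itself. Its projection therefore covers an interval on one side of $\eta_0$ in the line $\nu\cdot(\eta-\eta_0)=0$. Each side can be covered at most twice, so
\begin{equation}\label{mult}
\sum_{\xi^0\text{ above }\eta_0}I(\xi^0,\nu)\le2 .
\end{equation}
Let $\xi^0$ be imaginary. If $\nabla P(\xi^0)\ne0$, take $\nu$ normal to $Z_\theta$. Then $I\ge2$, with equality only if the curvature is nonzero. If $\nabla P(\xi^0)=0$, then $I\ge2$ for all $\nu$, with equality for all real $\nu$ only if the Hessian is definite. So \eqref{mult} proves (b).

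An oval of $V$ is a limit of ovals of $V_j$ with isomorphic kernel bundles, which gives (c) for ovals. Near a node of $V$, the curve of $V_j$ has critical points, and these are imaginary. So it has a node or a small oval there, which is twisted. If the node of $V$ had corank one, the nearby kernels would be spanned by a continuous nonvanishing real section, a contradiction. The corank is at most two because $P$ vanishes only to second order.
\end{proof}

\begin{prop}\label{continuation}
Let $V_t$ be a continuous path in $\mathcal V$ such that $V_{t_0}$ is a Harnack potential or a limit of Harnack potentials. Suppose that for some $\delta>0$,
\begin{equation}\label{tame}
\text{every critical point of $F_{V_t}$ with $0<|\eta|<\delta$ is admissible, if $|t-t_0|<\delta$.}
\end{equation}
Then $V_t$ is a Harnack potential for all $t$ near $t_0$.
\end{prop}

\begin{proof}
Consider first $t=t_0$. A component of $Z_\theta$ containing a point with very small or very large $|\eta|$ consists of admissible points, by \eqref{tame} or Lemma \ref{infty}. Any other component is compact, and so is a node or an oval by Lemma \ref{limit}(b). Parts (a) and (c) of that lemma show that $V_{t_0}$ is a Harnack potential.

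Now suppose that $t_j\to t_0$ and that $F_{V_{t_j}}$ has an inadmissible critical point $\xi_j$ with $\eta_j\neq0$. By \eqref{tame} and Lemma \ref{infty}, we may assume that $\xi_j$ tends to a critical point $\xi^0$ of $F_{V_{t_0}}$ with $\eta\ne0$. Lemma \ref{node} excludes the case where $\xi^0$ is a node. If $\xi^0$ is on an oval, it is a nondegenerate solution of $P=\nu\cdot\nabla P=0$, where $\nu$ is the tangent. The corresponding system for $\xi_j$ then has only one solution near $\xi^0$, which must be fixed by $\tau$. So $\xi_j$ is imaginary and lies on the perturbed oval. It is therefore admissible, a contradiction.
\end{proof}

\begin{lemma}\label{start}
There is $E_1>0$ such that $V_E$ is a Harnack potential for $-1\le E<E_1$.
\end{lemma}

\begin{proof}
The constant $V=1$ is a Harnack potential. Indeed, its Fermi curve is the union of the translates of the conic $wz=-1$. The conic has a real tangent only where $\alpha=0$ and $|\eta|=1$, and this is an oval surrounding the origin. It meets its translate by $-k$ at the two points with $\alpha=-k/2$, $\eta\perp k$ and $|\eta|^2=1+|k|^2/4$. No third translate passes through them, since the conic has at most two points above any $\eta$. So they are nodes of corank two.

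Join $1$ to $V_{-1}$ by the path $s\dv b+s^2|b|^2+(1-s)+sm$, $0\le s\le1$, and continue with $V_E$, $-1\le E<0$. Along this path $H_V(\xi)$ is positive definite for real $\xi$. The Fermi curve has no real point, so \eqref{tame} holds trivially. By Proposition \ref{continuation}, all these potentials are Harnack potentials.

It remains to check \eqref{tame} at $E=0$. By (B2), only a neighborhood of $\xi=0$ matters, and there the curve is $\lambda_1(\xi)=E$. For real $\nu$, the system $\lambda_1=E$, $\nu\cdot\nabla\lambda_1=0$ has two small solutions $\pm\xi$, counted with multiplicity. The pair is invariant under conjugation, so $\xi$ is real or purely imaginary. The set $\{\eta\ne0:\lambda_1(i\eta)=E\}$ is, near $0$, empty for $E\ge0$ and an oval surrounding the origin for $E<0$.
\end{proof}

\section{\bf Continuation of the acoustic branch}\label{s4}

In this section and the next we assume that \eqref{sr} holds and that \emph{there is no positive threshold}.

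For $0<E_0\le\infty$, let $\mathcal P(E_0)$ be the following statement. The potential $V_E$ is a Harnack potential for $0<E<E_0$, and there are a convex open set $U=-U$ and an even real-analytic function $e:U\to[0,E_0)$ such that:
\begin{enumerate}
\item[(P1)] $e=\lambda_1$ near $0$, $\nabla e\ne0$ in $U\setminus\{0\}$, and $e\to E_0$ at the boundary of $U$ (or at infinity);
\item[(P2)] for $0<E<E_0$, the set $U_E=\{e<E\}$ is convex and its boundary has positive curvature;
\item[(P3)] for real $\xi$, the eigenvalues $\lambda_n(\xi)<E_0$, listed with multiplicity, are the numbers $e(\xi+k)$ with $k\in\Gamma^*$ and $\xi+k\in U$.
\end{enumerate}
By (B1) and (P3), $|\nabla e|\le C\sqrt e$. Hence
\begin{equation}\label{ball}
U_E\supset B(0,c\sqrt E).
\end{equation}
If $E_0<\infty$, then $U$ has finite area by (P3), and is therefore bounded.

By (B2) and Lemma \ref{start}, $\mathcal P(E_0)$ holds for small $E_0$. The function $e$ is determined by analytic continuation, so $\mathcal P(E_0)$ holds as soon as $\mathcal P(E)$ holds for all $E<E_0$. We shall prove $\mathcal P(\infty)$ by showing that $\mathcal P(E_0)$ implies $\mathcal P(E_0+\delta)$ for some $\delta>0$.

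Assume then $\mathcal P(E_0)$ with $E_0<\infty$. Since $\partial U\subset F_{V_{E_0}}$, Lemma \ref{isolated} shows that $\partial U$ contains no segment. Fix $\xi_0\in\R^2$. Let $n\ge0$ be the multiplicity of $E_0$ at $\xi_0$, let $G$ be the matrix in (B3), and let $B(\zeta)$ be the linear part of $G$. Put
$$X=\partial U\cap(\xi_0+\Gamma^*),\qquad f_\kappa(\zeta)=e(\kappa+\zeta)-E_0\quad(\kappa\in X),$$
and extend $f_\kappa$ by zero outside $U-\kappa$. These functions are Lipschitz. By (P3), for small real $\zeta$ the negative eigenvalues of $G(\zeta)$ are exactly the negative numbers among the $f_\kappa(\zeta)$.

\begin{lemma}\label{cone}
We have $n=\#X$, and
\begin{equation}\label{planes}
\det\big(B(\zeta)-\mu\big)=\prod_{\kappa\in X}(v_\kappa\cdot\zeta-\mu),
\end{equation}
where $v_\kappa\ne0$ is an outer normal to $U$ at $\kappa$. Along some sequence $r\to0^+$, $f_\kappa(r\zeta)/r\to\min\{v_\kappa\cdot\zeta,0\}$ locally uniformly. If $\kappa\ne\kappa'$, then either $v_\kappa$ and $v_{\kappa'}$ are linearly independent, or $\kappa'=-\kappa$ and they point in opposite directions.
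\end{lemma}

\begin{proof}
Choose $r\to0^+$ so that each $f_\kappa(r\zeta)/r$ converges locally uniformly to a function $g_\kappa\le0$. The negative eigenvalues of $B(\zeta)$ are the negative numbers among the $g_\kappa(\zeta)$. For $t>0$ the quotient $g_\kappa(t\zeta)/t$ is continuous and takes finitely many values, so $g_\kappa$ is homogeneous of degree one. By (P2) the sets $\{g_\kappa<-s\}$, $s>0$, are convex. These two properties make $g_\kappa$ a convex function on the open convex cone $C_\kappa=\{g_\kappa<0\}$.

Fix $\zeta_0$, and let $l$ be the number of negative eigenvalues of $B(\zeta_0)$. For $\zeta$ near $\zeta_0$, the sum of the $l$ lowest eigenvalues of $B(\zeta)$ equals
$$\sum_{\kappa:\ \zeta_0\in C_\kappa}g_\kappa(\zeta).$$
By the min-max principle this sum is concave in $\zeta$. Each term is convex, so each term is affine near $\zeta_0$. It follows that $g_\kappa$ is linear on $C_\kappa$. Since $g_\kappa$ vanishes on $\partial C_\kappa$, we get $g_\kappa=\min\{v_\kappa\cdot\zeta,0\}$ for some vector $v_\kappa$.

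Let $X'$ be the set of $\kappa$ with $v_\kappa\ne0$. As $B(-\zeta)=-B(\zeta)$, the eigenvalues of $B(\zeta)$ are the numbers $v_\kappa\cdot\zeta$, $\kappa\in X'$, together with $n-\#X'$ zeros. Suppose that $n>\#X'$, and take $\zeta_0$ with $v_\kappa\cdot\zeta_0\ne0$ for all $\kappa\in X'$. Near $\zeta_0$ the orthogonal projection $\Pi(\zeta)$ onto $\ker B(\zeta)$ is smooth. Differentiating $B\Pi=0$ gives $\Pi(\zeta_0)B(\nu)\Pi(\zeta_0)=0$ for all $\nu$. By Lemma \ref{isolated} there are $\zeta_r\to\zeta_0$ such that $G(r\zeta_r)$ has simple eigenvalues. One of them is $o(r)$, and its unit eigenvector $\phi_r$ approaches $\ker B(\zeta_0)$. The derivative of this eigenvalue in any direction $\nu$ is $(B(\nu)\phi_r,\phi_r)+o(1)=o(1)$. Thus $E_0$ is a threshold, contrary to our assumption. Hence $n=\#X'$.

If $\kappa\in X\setminus X'$, choose $\zeta$ pointing from $\kappa$ into $U$ with $B(\zeta)$ invertible. Then $f_\kappa(r\zeta)=o(r)$ is an eigenvalue of $G(r\zeta)$, which is impossible. So $X'=X$. The half-plane $C_\kappa$ lies in the tangent cone of $U$ at $\kappa$, so $v_\kappa$ is the outer normal there. The last assertion holds because $U=-U$ and $\partial U$ contains no segment.
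\end{proof}

The next lemma excludes avoided crossings of every order.

\begin{lemma}\label{factor}
Each $f_\kappa$, restricted to $U-\kappa$, has an analytic extension $\tilde f_\kappa(\zeta)=v_\kappa\cdot\zeta+O(|\zeta|^2)$ to a neighborhood of $0$, and
\begin{equation}\label{sheets}
\det\big(G(\zeta)-\mu\big)=\prod_{\kappa\in X}\big(\tilde f_\kappa(\zeta)-\mu\big).
\end{equation}
\end{lemma}

\begin{proof}
Choose orthonormal coordinates $\zeta=(t,s)$ in which the second component $v_{\kappa,2}$ of every $v_\kappa$ is nonzero. Write the plane $v_\kappa\cdot\zeta=\mu$ as $s=a_\kappa\mu+b_\kappa t$. The pairs $(a_\kappa,b_\kappa)$ are distinct, and $b_\kappa=b_{\kappa'}$ for $\kappa\neq\kappa'$ only when $\kappa'=-\kappa$. By \eqref{planes} and the preparation theorem, $\det(G-\mu)$ is a unit times a Weierstrass polynomial $W(s;t,\mu)$ of degree $n$ in $s$. The terms of lowest order of $W$ and of its discriminant $\Delta(t,\mu)$ are
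$$\prod_\kappa(s-a_\kappa\mu-b_\kappa t)\qquad\text{and}\qquad\Delta_0=\prod_{\{\kappa,\kappa'\}}\big((a_\kappa-a_{\kappa'})\mu+(b_\kappa-b_{\kappa'})t\big)^2 .$$

We claim that the roots of $W$ are holomorphic near $(t,\mu)=0$. It is enough to show that their monodromy around each irreducible component of $\{\Delta=0\}$ is trivial. Indeed, small loops around these components normally generate the fundamental group of the complement in a small ball, and bounded single-valued roots extend holomorphically. The monodromy may be computed on any complex line that meets the component transversally, away from the origin.

\emph{Case 1: components not tangent to the $t$-axis.} For small $r>0$ such a component meets the line $\mu=-r$ transversally, at points with $|t|<Cr$. Take $C$ so large that all zeros of $\Delta_0(\cdot,-1)$ lie in $|t|<C$, and take $r$ in the sequence of Lemma \ref{cone}. By Hurwitz's theorem $\Delta(\cdot,-r)$ has exactly $2q$ zeros in the disc $|t|<Cr$, where $q$ is the number of pairs with $b_\kappa\ne b_{\kappa'}$.

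After dilation by $1/r$, the analytic convex curves $\{f_\kappa=-r\}$ converge locally to the lines $v_\kappa\cdot\zeta=-1$. By convexity they converge in $C^1$. So they are real-analytic graphs $s=s_\kappa(t)$ over the interval $|t|\le Cr$, and $W(s;t,-r)=\prod_\kappa(s-s_\kappa(t))$ there. When $b_\kappa\ne b_{\kappa'}$ the two graphs cross, which contributes at least two zeros to $\Delta=\prod(s_\kappa-s_{\kappa'})^2$. This accounts for all $2q$ zeros. Hence they are all real, and near each of them the roots $s_\kappa(t)$ are holomorphic. The monodromy is trivial.

\emph{Case 2: components tangent to the $t$-axis.} Such a component meets the line $t=r$ transversally, at points with $\mu=o(r)$. For $|\mu|\le cr$ the roots of $W(\cdot;r,\mu)$ separate into clusters according to the value of $b_\kappa$. A cluster with one root is holomorphic in $\mu$. Any other cluster comes from a pair $\kappa,-\kappa$, with $b_\kappa=b_{-\kappa}=:b_0$. It gives a factor
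$$\big(s-\gamma(\mu)\big)^2-D(\mu)$$
of $W$, with $\gamma$ and $D$ holomorphic. By Hurwitz's theorem $D$ has exactly two zeros in $|\mu|<cr$. We must show that they coincide.

On the real segment $\zeta=r(1,b_0+x)$, $|x|\le c'$, two eigenvalues $\mu_-\le\mu_+$ of $G$ are separated from the others, and
$$\mu_+/r\to\max\{v_{\kappa,2}\,x,\ v_{-\kappa,2}\,x\}\qquad\text{as }r\to0 .$$
The two slopes have opposite signs. So $\mu_+$ has an interior minimum at some $x_r\to0$, and its value there is $o(r)$. Suppose that $\mu_+>\mu_-$ at $x_r$ for a sequence $r\to0$. Then $\mu_+$ is simple at this point and $\partial_s\mu_+=0$. Its unit eigenvector $\phi_r$ approaches $\ker B(1,b_0)$, so its derivative in the direction $(1,b_0)$ is $(B(1,b_0)\phi_r,\phi_r)+o(1)=o(1)$. Again $E_0$ would be a threshold.

Therefore $\mu_+=\mu_-=:\mu_r$ at $x_r$ for all small $r$. At that point $G-\mu_r$ has corank two, so the quadratic factor vanishes together with its first derivatives in $s$ and $\mu$. This gives $D(\mu_r)=D'(\mu_r)=0$. Thus $D$ is a square in the disc, and the claim is proved.

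The roots of $W$ are now holomorphic functions with linear parts $a_\kappa\mu+b_\kappa t$. Since $a_\kappa\ne0$, we may solve for $\mu$ and obtain \eqref{sheets}. Each $\tilde f_\kappa$ is real for real $\zeta$, because the linear parts are real and distinct. The function $f_\kappa$ is an analytic root of \eqref{sheets} on the intersection of $U-\kappa$ with a small disc, which is connected. So it is one of the $\tilde f_{\kappa'}$ there, and comparison of linear parts gives $\kappa'=\kappa$.
\end{proof}

\begin{prop}\label{global}
The statement $\mathcal P(\infty)$ holds.
\end{prop}

\begin{proof}
Assume $\mathcal P(E_0)$ with $E_0<\infty$, and apply Lemma \ref{factor} at every $\xi_0$. We find that $e$ extends to an even analytic function near $\overline U$, with $\nabla e\ne0$ on $\partial U$. By compactness, (P3) holds for the extension up to some energy above $E_0$.

We next show that $\partial U$ has positive curvature. Near $\kappa\in\partial U$ write the complex curve $e=E_0$ as $s=g(t)=ct^p+\cdots$ with $c\ne0$, in tangential and normal coordinates centered at $\kappa$. By convexity $p$ is even. The set where $g'(t)$ is real consists of $p-1$ arcs through $0$, and it gives critical points of $F_{V_{E_0}}$. By Lemma \ref{limit}(a), these are real or imaginary points. So $t$ is real or purely imaginary on each arc. Hence $p-1\le2$, and $p=2$. It follows that (P1)--(P3) hold with $E_0+\delta$ in place of $E_0$.

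It remains to verify \eqref{tame} at $E_0$. Near a real point $\xi_0$, and for $E$ near $E_0$, the Fermi curve is the union of the smooth sheets $e(\kappa+\zeta)=E$, $\kappa\in X$. Since the curvature is nonzero, each sheet has locally at most one point with a given tangent. If the tangent is real, that point is real. Likewise, two sheets with independent normals meet in a single point, which is real. A nonreal critical point therefore lies on exactly two sheets, those of $\kappa$ and $-\kappa$, and $\kappa\in\frac12\Gamma^*$. Since $e$ is even, it satisfies
$$e(\kappa+\zeta)=e(\kappa-\zeta)=E .$$
The first equation defines a smooth complex curve $\mathcal C$ through $0$. It is invariant under $\zeta\mapsto-\zeta$ and under conjugation, and it is tangent to $\partial U-\kappa$. By the curvature condition, $e(\kappa+\zeta)-E_0$ has a zero of order exactly two at $0$ on $\mathcal C$. So the system has two solutions $\pm\zeta$, and a nonreal solution is purely imaginary. At such a point the two sheets have nonreal tangents and are exchanged by $\tau$, so it is a node. Finally, $G(\zeta)-\tilde f_\kappa(\zeta)$ has corank at least two at the real points of $\mathcal C$, because it is Hermitian there. By analytic continuation of its minors, the same holds on all of $\mathcal C$. Thus the node is twisted.

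Proposition \ref{continuation} now gives $\mathcal P(E_0+\delta)$ for some $\delta>0$, which completes the proof.
\end{proof}

\section{\bf A Borg theorem in the plane}\label{s5}

We keep the assumptions of Section \ref{s4}. Thus $V_E$ is a Harnack potential for every $E>0$. By Lemmas \ref{count} and \ref{limit}(b) its holes are pairwise disjoint. Here one also uses that positive points lie above all $\eta$ in a punctured neighborhood of a node. Above each $\eta\neq0$ outside the holes there is exactly one positive point. For $\beta\ne0$ define $\mathsf a_E(\beta)\in\R^2/\Gamma^*$ to be the real part of this point, and put $\mathsf a_E(\beta)=\theta$ if $\eta$ lies in a hole belonging to $Z_\theta$.

The function $\mathsf a_E(\beta)$ is jointly continuous in $(E,\beta)$. Outside the holes and in their interiors this follows from the stability of positive points and of ovals. Above a node or a point of an oval, the curve has only one point. For nearby $E$, all points of the curve above nearby $\eta$ are close to it, and any hole containing such an $\eta$ has boundary points near it. This gives continuity in the remaining case.

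\begin{lemma}\label{lift}
The function $\mathsf a_E(\beta)$ has a continuous lift to $\R^2$, denoted by the same symbol, such that
\begin{equation}\label{a-bounds}
|\mathsf a_E(\beta)|\ge c\sqrt E\qquad\text{and}\qquad\lim_{|\beta|\to\infty}\big(\mathsf a_E(\beta)-\beta\big)=0 .
\end{equation}
As $r\to0^+$, $\mathsf a_E(r\nu)$ tends to the point of $\partial U_E$ with outer unit normal $\nu$. These limits are locally uniform in $E>0$. There is a neighborhood of the origin, locally uniform in $E$, which no oval meets.
\end{lemma}

\begin{proof}
Let $\xi(t)$ parametrize $\partial U_E$ counterclockwise by arclength, and extend it holomorphically to small $|\Im t|$. Then $w'=e^{i\vartheta(t)}$ and $z'=e^{-i\vartheta(t)}$, with $\vartheta'>0$ for real $t$. For $t=x-iy$ with small $y>0$ we have $|z'|<|w'|$ and
$$\beta=y\,\nu(x)+O(y^3),$$
where $\nu(x)$ is the outer normal. Since the curvature is positive, this collar is mapped diffeomorphically onto a punctured neighborhood of $\beta=0$. Its points are positive, apart from isolated singular points of the Fermi curve. By Lemma \ref{count}, no oval meets this neighborhood, and $\Re\xi(t)$ is a lift of $\mathsf a_E$ on it. The fundamental group of $(0,\infty)\times(\R^2\setminus\{0\})$ is generated by a small loop around the origin. So this lift extends to all $(E,\beta)$. It is odd in $\beta$, because it is odd near $0$.

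For a unit vector $\nu$, the function $r\mapsto\nu\cdot\mathsf a_E(r\nu)$ is increasing outside the holes, by \eqref{mono}, and constant in each hole. Its limit at $r=0$ is $\sup_{\xi\in U_E}\nu\cdot\xi$. With \eqref{ball} this proves the first part of \eqref{a-bounds}. By \eqref{wz} and Lemma \ref{infty}(a), the distance from $\mathsf a_E(\beta)-\beta$ to $\Gamma^*$ tends to zero as $|\beta|\to\infty$. By connectedness, $\mathsf a_E(\beta)-\beta$ converges to a single point of $\Gamma^*$. By oddness this point is $0$.
\end{proof}

\begin{lemma}\label{no-ovals}
For every $E>0$, the Fermi curve of $V_E$ has no oval.
\end{lemma}

\begin{proof}
On each hole the lift $\mathsf a_E$ is a constant in $\frac12\Gamma^*$, which we call the label of the hole. Fix $\ell\in\frac12\Gamma^*$, and let $S$ be the set of $E>0$ for which there is an oval with label $\ell$. This set is open, and it is bounded by \eqref{a-bounds}. Suppose that it is not empty, and let $E_2=\sup S$. Then $E_2\notin S$.

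Take $E_j\in S$ tending to $E_2$, and points $\eta_j$ on the corresponding ovals. By Lemma \ref{lift} they stay in a compact subset of $\R^2\setminus\{0\}$, so we may assume that $\eta_j\to\eta_0\neq0$. The point $\ell+i\eta_0$ lies on the Fermi curve at energy $E_2$, and its hole has label $\ell$. Since $E_2\notin S$, it is a node.

Choose a real local equation $P_E$, analytic in $E$, with positive definite Hessian in $\eta$. The minimum $\mathsf m(E)$ of $P_E(\ell+i\eta)$ near $\eta_0$ is analytic in $E$. The node is twisted, so $\mathsf m\le0$ near $E_2$ by Lemma \ref{node}. Also $\mathsf m(E_j)<0$, so $\mathsf m$ does not vanish identically. Hence $\mathsf m(E)<0$ for $E$ slightly larger than $E_2$. For such $E$ there is an oval near $\eta_0$, and its label is $\ell$. This contradicts the choice of $E_2$.
\end{proof}

\begin{thm}\label{rigid}
Suppose that \eqref{sr} holds and that $-\rho^{-1}\dv(\sigma\nabla)$ has no positive threshold. Then $\sigma$ and $\rho$ are constant.
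\end{thm}

\begin{proof}
Fix $E>0$ and let $\Sigma=\{\mathsf a_E(\beta)+i\eta:\eta\ne0\}\subset\C^2$. By Lemma \ref{no-ovals} all holes are nodes, and near a node $\Sigma$ is the positive branch. So $\Sigma$ is a nonsingular complex curve, homeomorphic to the punctured plane, and $w$ is a local coordinate on it.

By \eqref{wz} and \eqref{a-bounds}, $w=2\beta+o(1)$ and $z=o(1)$ as $|\beta|\to\infty$. Thus $w$ is a proper local homeomorphism of degree one near infinity, and hence a coordinate on that end of $\Sigma$. There $z$ is a holomorphic function of $w$ vanishing at $\infty$. So $wz=\xi\cdot\xi$ extends holomorphically to $\Sigma\cup\{\infty\}$. Its imaginary part tends to $0$ as $\beta\to0$, by Lemma \ref{lift}. By the maximum principle $wz$ is constant. The points in Lemma \ref{infty}(c) eventually lie on $\Sigma$, so the constant is $-[V_E]$. Letting $\beta\to0$ gives
\begin{equation}\label{circle}
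|\xi|^2=E\,[m]-[\,|b|^2\,]\qquad\text{for }\xi\in\partial U_E .
\end{equation}
The right side is positive for all $E>0$. Hence $b=0$, and $\sigma$ is constant.

Now \eqref{circle} says that $\lambda_1(\xi)=|\xi|^2/[m]$ for small $\xi$. This is the Rayleigh quotient of the constant function, which must therefore be an eigenfunction. So $|\xi|^2=\lambda_1(\xi)\,m(x)$ almost everywhere, and $m$ is constant.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
If $A$ is trivial, the Bloch eigenvalues are $A_0(\xi+k)\cdot(\xi+k)$, and there is no positive threshold. The converse follows from Lemma \ref{iso} and Theorem \ref{rigid}. This proves (i).

For (ii), let $\phi\in H^2(\mathbb T)$ be the positive periodic ground state, with eigenvalue $E_{\min}$. Conjugation by $\phi$ transforms $-\Delta+V-E_{\min}$ into $-\rho^{-1}\dv(\sigma\nabla)$ with $\sigma=\rho=\phi^2$, and \eqref{sr} holds. If there is no threshold above $E_{\min}$, then $\phi$ is constant, and so $V=E_{\min}$. The converse is clear.
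\end{proof}

\section{\bf Uniform boundary controllability}\label{s6}

It remains to turn slow Bloch waves into solutions that are invisible from the boundary. We do this with Gaussian packets, in the spirit of the localized waves of \cite{ABR}. The dimension is now arbitrary.

\begin{prop}\label{packet}
Let $A$ satisfy \eqref{A} and let $E>0$. Suppose that for every $v>0$ there are a point $\xi_0\in\R^d$ and a holomorphic family of nonzero Bloch solutions
$$\L_1\big(e^{i\xi\cdot y}\phi_\xi\big)=\lambda(\xi)\,e^{i\xi\cdot y}\phi_\xi,\qquad\phi_\xi\in H^1(\R^d/\mathbb Z^d),$$
defined near $\xi_0$, with $|\lambda(\xi_0)-E|+|\nabla\lambda(\xi_0)|<v$. Then for every $\Lambda>E$ and $T>0$ the estimate \eqref{expcost} holds for some $c,\e_0>0$.
\end{prop}

\begin{proof}
Fix a ball $B(x_0,2r_0)\subset\Omega$ and a number $\Lambda_1\in(E,\Lambda)$, and put $\omega=\sqrt\lambda$. Choose the family so that, on a complex neighborhood of a small closed ball $\mathcal B\subset\R^d$ centered at $\xi_0$,
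$$|\lambda|\le\Lambda_1\qquad\text{and}\qquad T|\nabla\omega|\le r_0/2 .$$
By elliptic regularity $\phi_\xi$ is holomorphic with values in $C^1$. The function
$$W(x,t)=\int_{\mathcal B}\exp\Big(\frac{-(\xi-\xi_0)\cdot(\xi-\xi_0)+i\xi\cdot(x-x_0)-i\omega(\xi)t}{\e}\Big)\phi_\xi(x/\e)\,d\xi$$
solves $(\partial_t^2+\L_\e)W=0$ in $\R^{d+1}$. The substitution $\xi=\xi_0+\sqrt\e\,\xi'$ gives
$$|W(x,0)|=(\pi\e)^{d/2}\Big(e^{-|x-x_0|^2/4\e}\,|\phi_{\xi_0}(x/\e)|+O(\sqrt\e)\Big).$$
Hence
\begin{equation}\label{mass}
\|W(\cdot,0)\|_{L^2(B(x_0,\sqrt\e))}\ge c\,\e^{3d/4}.
\end{equation}

Let $|x-x_0|\ge r_0$ and $|t|\le T$. Take $\psi\in C_0^\infty(\mathcal B)$ with $0\le\psi\le1$ and $\psi=1$ near $\xi_0$. Deform the contour to $\xi+i\gamma\psi(\xi)(x-x_0)/|x-x_0|$, where $\gamma\le r_0/4$ is small and positive. On the new contour the real part of the numerator in the exponent is at most $-|\xi-\xi_0|^2-\gamma\psi r_0/4\le-c$. Applying $\L_\e^j$ inserts the factor $(\lambda(\xi)\e^{-2})^j$ in the integral. So for these $(x,t)$ and all $j\ge0$,
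$$|\L_\e^jW|+|\nabla\L_\e^jW|\le C(\Lambda_1\e^{-2})^je^{-c/\e}.$$
Here and below, powers of $\e$ that do not depend on $j$ are absorbed in the exponential.

Choose $\chi\in C_0^\infty(\Omega)$ equal to $1$ on $B(x_0,r_0)$, and set $R_j=\L_\e(\chi\L_\e^jW)-\chi\L_\e^{j+1}W$. In the norm of $L^2(\Omega)$, for $|t|\le T$,
$$\|R_j\|\le C(\Lambda_1\e^{-2})^je^{-c/\e},\qquad\|\chi\L_\e^jW\|\le C(\Lambda_1\e^{-2})^j .$$
Let $N=\Lambda\e^{-2}$, let $\Pi$ be the orthogonal projection onto $\mathcal A_N$, and let $\Pi'=I-\Pi$. The spectral theorem gives
$$N\|\Pi'\chi\L_\e^jW\|\le\|\L_\e\Pi'\chi\L_\e^jW\|\le\|\Pi'\chi\L_\e^{j+1}W\|+\|R_j\| .$$
Since $\Lambda_1<\Lambda$, iteration yields $\|\L_\e\Pi'\chi W\|\le Ce^{-c/\e}$.

Let $u_\e$ solve \eqref{wave} with the same initial data as $\Pi\chi W$. These data lie in $\mathcal A_N$, after complexification. Because $(\partial_t^2+\L_\e)\Pi\chi W=\Pi R_0$, Duhamel's formula gives $\|\L_\e(u_\e-\Pi\chi W)\|\le Ce^{-c/\e}$. Therefore
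\begin{equation}\label{close}
\sup_{0\le t\le T}\|\L_\e(u_\e-\chi W)\|\le Ce^{-c/\e}.
\end{equation}
For $f\in H^2(\Omega)\cap H_0^1(\Omega)$, the Rellich identity (see \cite[Section 4]{LS}) and the bound $|\nabla(A(x/\e))|\le C/\e$ give
$$\int_{\partial\Omega}|\nabla f|^2\,dS\le C\e^{-1}\|\nabla f\|^2+C\|\nabla f\|\,\|\L_\e f\|\le C\e^{-1}\|\L_\e f\|^2 .$$
Apply this to $f=u_\e-\chi W$, which equals $u_\e$ near $\partial\Omega$. We find that the boundary integral in \eqref{obs} is at most $Ce^{-c/\e}$. By \eqref{mass}, \eqref{close} and Poincar\'e's inequality, the left side of \eqref{obs} is at least $c\,\e^{3d/2}$. Passing to the real or the imaginary part of $u_\e$ proves \eqref{expcost}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
If $A$ is not trivial, Theorem \ref{main2} provides a positive threshold. Let $\Lambda_*$ be the infimum of the positive thresholds. A simple eigenvalue and its eigenfunction extend holomorphically in $\xi$, so Proposition \ref{packet} applies at every positive threshold. This proves (ii).

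Suppose that $A$ is trivial. The maps $\Phi_\e(x)=\e\Phi(x/\e)$ preserve area and are bi-Lipschitz, uniformly in $\e$. The $C^1$ domains $\Omega_\e=\Phi_\e(\Omega)$ have diameters bounded by some $r$ independent of $\e$. Let $u_\e$ solve \eqref{wave} with data in some $\mathcal A_N$, so that $u_\e$ is $C^1$ up to the boundary. By \eqref{trivial}, $v=u_\e\circ\Phi_\e^{-1}$ solves the Dirichlet problem for $\partial_t^2-\dv(A_0\nabla)$ in $\Omega_\e$. Let $\mathcal E$ be its conserved energy, fix $x_0\in\Omega_\e$, and let $\mathbf n$ be the outer normal. The classical multiplier $(x-x_0)\cdot\nabla v+v/2$ \cite{Lions} gives
$$T\mathcal E\le\frac12\int_0^T\!\!\!\int_{\partial\Omega_\e}\big((x-x_0)\cdot\mathbf n\big)\,A_0\nabla v\cdot\nabla v\,dS\,dt+Cr\,\mathcal E ,$$
where $C$ depends only on $A_0$. For $T\ge2Cr$ the last term can be absorbed. Changing variables back to $\Omega$, we obtain \eqref{obs} with $K\le C'/T$, where $C'$ is independent of $\e$ and $N$. This proves (i).
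\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{fibre}]
By Theorem \ref{main2}, the planar operator $-\dv(a\nabla)$ has a positive threshold $E$. For $d>2$ write $\xi=(\xi',\xi'')\in\C^2\times\C^{d-2}$, and look for Bloch solutions whose periodic factor depends only on $(y_1,y_2)$. They are the planar Bloch solutions of $-\dv(a\nabla)+(\xi''\cdot\xi'')\,a$. Each simple eigenvalue in \eqref{threshold} extends to a holomorphic function of $\xi$ which is even in $\xi''$. Its $\xi''$-gradient therefore vanishes at $\xi''=0$, and Proposition \ref{packet} applies.
\end{proof}

\end{document}
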